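\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\corank}{\operatorname{corank}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{Finitely Generated Mordell--Weil Groups over\\ False Tate Curve Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$, of arbitrary rank. For a positive proportion of primes $p$, we construct infinitely many false Tate curve extensions $\Q(\mu_{p^\infty},m^{1/p^\infty})$ over which the Mordell--Weil group of $E$ is finitely generated. We assume neither the vanishing of a $\mu$-invariant nor the finiteness of a Tate--Shafarevich group.
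\end{abstract}

\section{Introduction}\label{intro}
One of the oldest problems in the Iwasawa theory of elliptic curves, going back to Mazur \cite{Mazur}, is to decide over which infinite extensions the Mordell--Weil theorem remains true. Let $E/\Q$ be an elliptic curve of conductor $N$, and let $p \nmid N$ be an odd prime. By the work of Kato \cite[theorem 14.4]{Kato} and Rohrlich \cite{Rohrlich}, the group $E(\Q(\mu_{p^\infty}))$ is finitely generated.

Far less is known over non-abelian $p$-adic Lie extensions. The basic example is the false Tate curve extension
\[
F_m \;:=\; \bigcup_{n\geq 1}\Q\big(\mu_{p^n},\sqrt[p^n]{m}\big),
\]
where $m$ is a positive integer which is not a $p$-th power. Its Galois group $\Z_p\rtimes\Z_p^\times$ has a self-dual irreducible representation $\rho_n$ of dimension $p^n-p^{n-1}$ for every $n\geq1$. When $m$ is prime to $N$, the root number of $E$ twisted by $\rho_n$ is the Legendre symbol $\big(\frac{-N}{p}\big)$ (see V.~Dokchitser \cite{Vlad}).

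If this sign is $-1$, the Birch and Swinnerton-Dyer conjecture predicts that $E(F_m)$ has infinite rank. The corresponding growth of Selmer groups was studied by Coates, Fukaya, Kato and Sujatha \cite{CFKS}, and related to Heegner points by Darmon and Tian \cite{DT}. If the sign is $+1$, one may ask whether $E(F_m)$ can be finitely generated.

The closest earlier results are due to Hachimori and Venjakob \cite{HV}. Take $p$ to be ordinary, and put $H=\Gal(F_m/\Q(\mu_{p^\infty}))$. Assuming that the cyclotomic $\mu$-invariant of $E$ over $\Q(\mu_p)$ is zero, they show that the dual Selmer group over $F_m$ is a finitely generated $\Z_p[[H]]$-module, and they compute its rank $\tau$. In general this bounds the Mordell--Weil rank in the $n$-th layer by $O(p^n)$. It gives finite generation when $\tau=0$, and many examples may be found in \cite{DDcomp}. However, $\tau=0$ forces $E(\Q)$ to be finite. We know of no earlier example of a curve of positive rank for which $E(F_m)$ was shown to be finitely generated.

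For finite cyclic extensions, Mazur and Rubin \cite{MRstab} prevent the appearance of new points on a curve of any rank by a careful choice of the ramified primes. Kriz and Nordentoft \cite{KN} have analytic results of the same kind. Here we will find one finite set of primes which controls every layer of a false Tate curve extension. We work under the following hypotheses.

\medskip\noindent
\textit{Hypothesis (Ord):} $p\geq5$, and $a_p(E)\not\equiv 0,1 \bmod p$.

\medskip\noindent
\textit{Hypothesis (Im):} the image of $G_\Q$ in $\mathrm{Aut}(E[p])$ contains the normaliser of a split Cartan subgroup.

\medskip\noindent
\textit{Hypothesis (Tam):} at each prime of multiplicative reduction, the valuation of the minimal discriminant of $E$ is prime to $p$.

\begin{theorem}\label{theorem1}
Suppose that Hypotheses (Ord), (Im) and (Tam) hold, and that $\big(\frac{-N}{p}\big)=1$. Then there is a positive integer $m_0$, prime to $pN$, with the following property. Let $m=m_0m'$, where $m'>1$ is any squarefree product of primes $\ell\nmid pNm_0$ whose Frobenius acts on $E[p]$ as $-1$. Then
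\[
\corank_{\Z_p}\Sel_{p^\infty}(E/L)\;=\;\corank_{\Z_p}\Sel_{p^\infty}\big(E/L\cap\Q(\mu_{p^\infty})\big)
\]
for every number field $L\subset F_m$.
\end{theorem}

\begin{theorem}\label{theorem2}
For $E$, $p$ and $m$ as in Theorem \ref{theorem1}, we have
\[
E(F_m)\;=\;E\big(\Q(\mu_{p^\infty})\big).
\]
In particular $E(F_m)$ is finitely generated, and $E\big(\Q(\sqrt[p^n]{m})\big)=E(\Q)$ for all $n$.
\end{theorem}

If $E$ has no complex multiplication, the three hypotheses hold for a set of primes of density one, by theorems of Serre \cite{Serre72,Serre81}. If $E$ has complex multiplication, they hold for all primes which split in the CM field, outside a set of density zero. The sign condition says that $p$ splits in $\Q(\sqrt{-N})$. We therefore have a statement with no hypotheses on the curve.

\begin{corollary}
Let $E$ be any elliptic curve over $\Q$. For a set of primes $p$ of density at least $1/4$ (at least $1/2$ in the non-CM case), there are infinitely many false Tate curve extensions $F_m$ with $E(F_m)$ finitely generated.
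\end{corollary}

Our method constructs $m$. It does not decide the question for an integer $m$ given in advance, and it does not prove that the twisted $L$-values are non-zero.

In \S\S\ref{section2}--\ref{section4} we choose the primes dividing $m_0$ so that a modified mod $p$ Selmer group vanishes. The transverse local conditions and the rank-lowering technique come from Mazur and Rubin \cite{MRkoly,MRstab}. In \S\ref{section5} we refine this choice to allow for a positive $\mu$-invariant. We deduce in \S\ref{section6} a matrix relation between the actions of the two generators of $\Gal(F_m/\Q(\mu_p))$ on the dual Selmer group. In \S\ref{section7} we show that this relation has no non-zero solution in an irreducible Artin representation which is non-trivial on $H$. The assumptions of Theorem \ref{theorem1} are in force throughout.

\section{Selmer Groups Modulo $p$}\label{section2}
Put $K=\Q(\mu_p)$, let $\mathfrak p$ be its prime above $p$, and fix a primitive $p$-th root of unity $\zeta$. We write $\Gal(\Q(\mu_{p^\infty})/\Q)=\Delta\times\Gamma$ as usual. Let $\gamma\in\Gamma$ be the element with cyclotomic character $1+p$, and put $S=\gamma-1$. Fix a generator $g$ of $\F_p^\times$, and let $\delta\in\Delta$ send $\zeta$ to $\zeta^g$. For an $\F_p[\Delta]$-module $M$ and $k\in\Z/(p-1)\Z$, the part of \emph{degree} $k$ is the subspace $M^{(k)}$ on which $\delta$ acts as $g^k$.

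Let $\tilde E$ be the reduction of $E$ at $p$, and $E^+$ the kernel of $E[p]\to\tilde E[p]$. By (Ord), the group $G_{K_\mathfrak p}$ acts non-trivially on both $E^+$ and $\tilde E[p]$. By (Im), the $G_K$-module $E[p]$ is absolutely irreducible, and some element of $G_K$ acts on it as $-1$. The image of $G_\Q$ in $\mathrm{Aut}(E[p])$ has no quotient of order $p$, since it either has order prime to $p$ or contains $\mathrm{SL}_2(\F_p)$.

Let $\Sigma$ be a finite set of primes not dividing $pN$. Let $W$ be a finite $\F_p[G_K]$-module, unramified outside $\Sigma\cup\{p\}$, on which $G_K$ acts through a $p$-group. We define
\[
\HH(\Sigma,W)\;\subset\;H^1(K,E[p]\otimes W)
\]
to be the group of classes which are unramified outside $\Sigma\cup\{p\}$ and vanish in $H^1(K_\mathfrak p,\tilde E[p]\otimes W)$. Since all composition factors of $W$ are trivial,
\begin{equation}\label{H0}
H^0(K,E[p]\otimes W)\;=\;H^0(K_\mathfrak p,\tilde E[p]\otimes W)\;=\;0 .
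\end{equation}

Put $R_j=\F_p[S]/(S^j)$, with $G_\Q$ acting through $\Gamma$. Using (\ref{H0}), and the fact that $R_j$ is unramified outside $p$, we see that for $i\leq j$ multiplication by $S^{j-i}$ identifies $\HH(\Sigma,R_i)$ with the $S^i$-torsion in $\HH(\Sigma,R_j)$. The direct limit $\mathcal S$ of the groups $\HH(\emptyset,R_j)$ thus has finite $S$-torsion, so
\[
\mathcal S^{(k)}\;\cong\;\big(\F_p((S))/\F_p[[S]]\big)^{\mu_k}\oplus C_k
\]
with $C_k$ of finite length $\lambda_k$. We set
\[
\mu=\max_k\mu_k,\qquad \lambda=\sum_k\lambda_k,\qquad s=(p-1)\mu .
\]
One expects that $\mu=0$. Geng and Zhai \cite{GZ} prove Greenberg's conjecture $\mu_0=0$ for all large ordinary $p$, but we will not use any result of this kind.

We fix a power $q\geq p$ of $p$ with $q>\lambda+s$, and put
\[
R\;=\;R_q\;=\;\F_p[\Gamma/\Gamma^q].
\]
Let $\iota$ be the involution of $R$ which inverts $\gamma$. Identifying $\mu_p$ with $\F_p$ by means of $\zeta$, we extend the Weil pairing $[\;,\;]$ to $E[p]\otimes R$ by the rule $[x\otimes a,y\otimes b]=[x,y]\,ab^\iota$. Its coefficient at the identity of $\Gamma/\Gamma^q$ identifies $E[p]\otimes R$ with its Cartier dual.

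For $W=\F_p$ or $R$, each local condition defining $\HH(\emptyset,W)$ is its own annihilator under local Tate duality. By Poitou--Tate duality, if we relax a self-dual system of local conditions at finitely many places, then the image of the resulting Selmer group in the sum of the local cohomology groups at those places is its own annihilator. We refer to \cite[\S2.3]{DDT} and \cite[\S2.3]{MRkoly} for these facts.

\begin{lemma}\label{parity}
Put $d_k=\dim\HH(\emptyset,\F_p)^{(k)}$. Then $d_k=d_{-k}$ for all $k$, and $\sum_k d_k$ is even.
\end{lemma}
{\it Proof.}
The space $\HH(\emptyset,\F_p)^{(k)}$ is a Selmer group over $\Q$ for the Tate twist $E[p](-k)$, and its dual Selmer group is $\HH(\emptyset,\F_p)^{(-k)}$. We apply the Greenberg--Wiles formula. The infinite place contributes $-1$. By (Ord), the groups $H^0$ and $H^2$ of $G_{\Q_p}$ vanish on all Tate twists of $E^+$ and $\tilde E[p]$, so the local condition at $p$ has dimension one and contributes $+1$. All other terms are zero. Hence $d_k=d_{-k}$.

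By (Tam), the Tamagawa numbers of $E/K$ are prime to $p$, so away from $p$ the unramified conditions are the Kummer conditions. As $p\nmid\#\tilde E(\F_p)$, the Kummer image at $\mathfrak p$ comes from the formal group. It is therefore contained in our local condition, and equal to it by self-duality. So $\HH(\emptyset,\F_p)=\Sel_p(E/K)$.

Its parts of degree $0$ and $(p-1)/2$ are the $p$-Selmer groups over $\Q$ of $E$ and of its twist $E'$ by the quadratic subfield of $K$. Neither curve has a rational point of order $p$. The Cassels--Tate pairing and the $p$-parity theorem \cite[theorem 1.4]{DDparity} now give
\[
(-1)^{d_0+d_{(p-1)/2}}\;=\;w(E)\,w(E')\;=\;\Big(\frac{-N}{p}\Big)\;=\;1 .
\]
The remaining degrees occur in pairs $\pm k$, so the sum is even.

\section{Auxiliary Primes}\label{section3}
Choose a basis $\varepsilon_1,\varepsilon_2$ of $E[p]$ which diagonalises the Cartan subgroup of (Im) and has $[\varepsilon_1,\varepsilon_2]=1$. Put $\phi_k=\diag(g^k,g^{1-k})$. A prime $\ell\nmid pN$, together with a place of $\overline\Q$ above it, will be called \emph{auxiliary of type $k$} if its Frobenius acts on $E[p]$ as $\phi_k$, and
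\[
\ell^{\,p-1}\;\equiv\;(1+p)^q \mod p^2q .
\]
Such a prime is congruent to $g$ modulo $p$, so it is inert in $K$. The group $G_{K_\ell}$ acts trivially on $E[p]\otimes R$.

Take a Frobenius element of $G_{\Q_\ell}$ which fixes a $p$-th root of $\ell$, and let $\sigma_\ell$ be its $(p-1)$-th power. Let $\tau_\ell$ be an element of inertia which multiplies $\sqrt[p]{\ell}$ by $\zeta$. For $W=\F_p$ or $R$, the two maps
\[
u_\ell(c)=c(\sigma_\ell),\qquad r_\ell(c)=c(\tau_\ell)
\]
identify $H^1(K_\ell,E[p]\otimes W)$ with $(E[p]\otimes W)^2$. The cup product of the unramified character sending $\sigma_\ell$ to $1$ with the Kummer class of $\ell$ has invariant $\pm1/p$. So, up to a sign independent of $\ell$, the $W$-valued local pairing is
\begin{equation}\label{localpairing}
\langle c,c'\rangle_\ell\;=\;[u_\ell(c),r_\ell(c')]-[r_\ell(c),u_\ell(c')] .
\end{equation}
In particular, the unramified condition $r_\ell=0$ and the transverse condition $u_\ell=0$ are both self-dual. Conjugating by Frobenius gives
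\begin{equation}\label{equivariance}
u_\ell(\delta c)=\phi_k\,u_\ell(c),\qquad r_\ell(\delta c)=g^{-1}\phi_k\,r_\ell(c).
\end{equation}

\begin{lemma}\label{chebotarev}
Let $W=\F_p$ or $R$, and let $M\subset H^1(K,E[p]\otimes W)$ be a $\Delta$-stable free $W$-module of finite rank. Let $f:M\to E[p]\otimes W$ be a $W$-linear map with $f(\delta c)=\phi_kf(c)$. Then there are infinitely many auxiliary primes $\ell$ of type $k$ such that $r_\ell|_M=0$ and $u_\ell|_M=f$.
\end{lemma}
{\it Proof.}
Put $L=\Q(E[p],\mu_{p^2q})$, so that
\[
\Gal(L/\Q)\;=\;\Gal(\Q(E[p])/\Q)\times\Gamma/\Gamma^{pq}.
\]
The central element $(-1,1)$ lies in $\Gal(L/K)$. Hence $H^1(L/K,E[p])=0$, and restriction to $G_L$ is injective on $H^1(K,E[p])$. Evaluating cocycles gives a $G_\Q$-equivariant homomorphism
\[
\mathrm{ev}:G_L\longrightarrow\Hom_W(M,E[p]\otimes W).
\]

We claim that it is surjective. Its image is stable under $\Gamma$, so is a $W$-submodule, and by Nakayama's lemma we may reduce modulo $S$. The reduction map $M/SM\to H^1(K,E[p])$ is injective. Indeed, when $W=R$, a class with trivial reduction is killed by $S^{q-1}$, and so lies in $SM$ because $M$ is free. Since $E[p]$ is absolutely irreducible, any proper $G_K$-submodule of $\Hom(M/SM,E[p])$ annihilates a non-zero element of $M/SM$. For the image of $\mathrm{ev}$ this would contradict the injectivity of restriction, so the claim holds.

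Choose $\sigma\in G_\Q$ which acts as $\phi_k$ on $E[p]$, and for which $\sigma^{p-1}$ has image $\gamma^q$ in $\Gamma/\Gamma^{pq}$. Both $f$ and the map $c\mapsto c(\sigma^{p-1})$ are $\sigma$-invariant elements of $\Hom_W(M,E[p]\otimes W)$. Replacing $\sigma$ by $x\sigma$, with $x\in G_L$, adds $\sum_{i=0}^{p-2}\sigma^i\,\mathrm{ev}(x)$ to the second map. As $p-1$ is invertible, this sum can be any invariant element. We may therefore arrange that $c(\sigma^{p-1})=f(c)$ for all $c \in M$. The lemma follows from Chebotarev's theorem for the fixed field of the kernel of $\mathrm{ev}$.

\section{Lowering the Selmer Rank}\label{section4}
For a finite set $\Sigma$ of auxiliary primes, put
\[
\Sel(\Sigma)\;=\;\{c\in\HH(\Sigma,\F_p)\;:\;u_\ell(c)=0\text{ for all }\ell\in\Sigma\}.
\]
We call $\Sigma$ \emph{rigid} if $\Sel(\Sigma)=0$.

\begin{prop}\label{rigid}
Every finite set of auxiliary primes is contained in a rigid set.
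\end{prop}
{\it Proof.}
Let $\ell\notin\Sigma$ be auxiliary, and relax the condition at $\ell$ in the definition of $\Sel(\Sigma)$. The image $\mathcal L$ of the relaxed group in $H^1(K_\ell,E[p])$ is a $\Delta$-stable Lagrangian plane for the symmetric form (\ref{localpairing}). The groups $\Sel(\Sigma)$ and $\Sel(\Sigma\cup\{\ell\})$ have the same kernel under localisation at $\ell$, and their images are
\[
\mathcal L\cap\{r_\ell=0\}\qquad\text{and}\qquad\mathcal L\cap\{u_\ell=0\}.
\]
Two complementary Lagrangian planes in a four-dimensional quadratic space belong to the same ruling. So these intersections have dimensions of equal parity, as in \cite{KMR}. By Lemma \ref{parity}, $\dim\Sel(\Sigma)$ is always even.

Suppose that $\Sel(\Sigma)^{(k)}\neq0$. By Lemma \ref{chebotarev}, we can choose $\ell$ of type $k$ with $u_\ell(\Sel(\Sigma))=\F_p\varepsilon_1$. Then $\mathcal L$ is spanned by $(\varepsilon_1,0)$ and a $\Delta$-eigenvector $(u,r)$ with $r\neq0$. Orthogonality gives $r\in\F_p\varepsilon_1$. By (\ref{equivariance}), the vector $(u,r)$ then has degree $k-1$, and $u\in\F_p\varepsilon_2$. It is also isotropic, so $2[u,r]=0$ and $u=0$. Thus adjoining $\ell$ removes one dimension in degree $k$ and adds one in degree $k-1$.

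If $\Sel(\Sigma)\neq0$, its dimension is at least two. Repeating the last step, we reach a group of the same dimension which is non-zero in both degrees $0$ and $1$. Now choose $\ell$ of type $0$ with $u_\ell(\Sel(\Sigma))=E[p]$. Then $\mathcal L=\{r_\ell=0\}$, so adjoining $\ell$ lowers the dimension by two. We conclude by induction.

\medskip
We will use coordinates indexed by the pairs $j=(\ell,i)\in\Sigma\times\{1,2\}$. Write $u_j$ and $r_j$ for the $\varepsilon_i$-coordinates of $u_\ell$ and $r_\ell$, and $g^{k(j)}$ for the eigenvalue of Frobenius at $\ell$ on $\varepsilon_i$. By (\ref{equivariance}), $u_j$ is supported in degree $k(j)$, and $r_j$ in degree $k(j)-1$.

Let $\Sigma_0$ be rigid and $\Sigma\supset\Sigma_0$. Define maps $\alpha,\beta:\HH(\Sigma,R)\to(E[p]\otimes R)^\Sigma$ by
\[
(\alpha_\ell,\beta_\ell)=
\begin{cases}
(u_\ell,\;r_\ell)&\text{if }\ell\in\Sigma_0,\\
(r_\ell,\,-u_\ell)&\text{otherwise.}
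\end{cases}
\]
We call a matrix \emph{graded} if its $(j,j')$-entry is zero unless $\beta_j$ and $\alpha_{j'}$ are supported in the same degree. For a $2\times2$ matrix over $R$, the adjoint with respect to $[\;,\;]$ is
\begin{equation}\label{adjoint}
\begin{pmatrix}a&b\\c&d\end{pmatrix}^{\!\dagger}=\begin{pmatrix}d^\iota&-b^\iota\\-c^\iota&a^\iota\end{pmatrix}.
\end{equation}
The matrix in the next lemma is a finite-level relative of the skew-Hermitian matrices of \cite{MRorg}.

\begin{lemma}\label{matrix}
The map $\alpha$ is an isomorphism. The matrix $A=\beta\alpha^{-1}$ is graded, and its $2\times2$ blocks satisfy $A_{\ell'\ell}=A_{\ell\ell'}^\dagger$. Further, the number $n_k$ of indices $j\in\Sigma_0\times\{1,2\}$ with $k(j)=k$ does not depend on $k$.
\end{lemma}
{\it Proof.}
The $S$-torsion in $\ker\alpha$ is $\Sel(\Sigma_0)=0$, so $\alpha$ is injective. The image of $\HH(\Sigma,R)$ in the local cohomology at $\Sigma$ is its own annihilator, and so has order $|R|^{2|\Sigma|}$. Hence $\alpha$ is bijective. The matrix $A$ is graded by (\ref{equivariance}). Global reciprocity and (\ref{localpairing}) give
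\[
\sum_{\ell\in\Sigma}[\alpha_\ell(c),\beta_\ell(c')]\;=\;\sum_{\ell\in\Sigma}[\beta_\ell(c),\alpha_\ell(c')],
\]
so $A$ is self-adjoint.

Now apply the same argument with $\F_p$ in place of $R$, and $\Sigma=\Sigma_0$. In degree $k$, the matrix $A$ maps a space of dimension $n_k$ to one of dimension $n_{k+1}$, with kernel of dimension $d_k$. By self-adjointness, its cokernel is dual to the kernel in degree $-k$. Lemma \ref{parity} gives $n_k=n_{k+1}$.

\section{Choosing the Exponents}\label{section5}
When $\Sigma$ is rigid, Lemma \ref{matrix} shows that there is a unique matrix $B_0$ over $R$ with
\[
r_j\;=\;\sum_{j'}(B_0)_{jj'}\,u_{j'}\qquad\text{on }\HH(\Sigma,R).
\]
For $e=(e_\ell)\in(\F_p^\times)^\Sigma$, we also write $e$ for the diagonal matrix in which each $e_\ell$ occurs twice. We need some control over the characteristic polynomial of $e^{-1}B_0$. A related use of auxiliary primes, to make a matrix over $\F_p((S))$ non-degenerate, occurs in the Euler system argument of \cite{Xu} and the work cited there.

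\begin{prop}\label{exponents}
There is a rigid set $\Sigma$, and an element $e\in(\F_p^\times)^\Sigma$, such that the polynomial $\det(Z-e^{-1}B_0)\in R[Z]$ has the following two properties: its value at $Z=1$ is a unit, and its coefficient of $Z^s$ is non-zero.
\end{prop}
{\it Proof.}
Fix a rigid set $\Sigma_0$. We will adjoin a set $\Sigma_1$ of $s$ primes, consisting of $\mu$ primes of each type $k\in\Z/(p-1)\Z$. (If $\mu=0$, then $\Sigma_1$ is empty.)

\medskip\noindent
\textit{Step 1: prescribing the matrix.}
Consider any graded self-adjoint matrix indexed by $(\Sigma_0\cup\Sigma_1)\times\{1,2\}$ which extends the matrix $A$ of $\Sigma_0$. The primes of $\Sigma_1$ can be chosen so that the matrix $A$ of $\Sigma_0\cup\Sigma_1$ agrees with it, except possibly in the blocks $A_{\ell\ell}$ with $\ell\in\Sigma_1$.

To see this, choose the primes one at a time. Adjoining $\ell$ does not change the earlier blocks. The new row of blocks, outside the diagonal, is the restriction of $-u_\ell$ to the previous group $\HH$. That group is free over $R$ by Lemma \ref{matrix}, so the row may be prescribed by Lemma \ref{chebotarev}. The new column is determined by self-adjointness.

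\medskip\noindent
\textit{Step 2: one non-zero minor.}
For a function $i:\Sigma_1\to\{1,2\}$, let $P_i$ be the principal minor of $A$ on the indices
\[
\big(\Sigma_0\times\{1,2\}\big)\;\cup\;\{(\ell,i(\ell)):\ell\in\Sigma_1\}.
\]
The only entries of the uncontrolled blocks which occur in $P_i$ are diagonal entries. These vanish because $A$ is graded. So each $P_i$ depends only on the prescribed matrix.

Take $i$ to be the constant function $\mathbf 1$. The corresponding submatrix splits according to degree, and its part of degree $k$ has the form
\[
\begin{pmatrix}A^{(k)}&*\\ *&*\end{pmatrix}.
\]
Here $A^{(k)}$ comes from $\Sigma_0$, and is square by Lemma \ref{matrix}. There are $\mu$ further rows, from the primes of type $k$, and $\mu$ further columns, from the primes of type $k+1$.

The starred entries can be chosen arbitrarily. Indeed, by (\ref{adjoint}), self-adjointness relates an entry in row or column $(\ell,1)$ to an entry in column or row $(\ell,2)$, and for $\ell\in\Sigma_1$ the latter lies outside our submatrix. It also preserves the property of being graded.

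The kernel of $A^{(k)}$ is $\HH(\emptyset,R)^{(k)}\cong R^{\mu_k}\oplus C_k$. Its Smith normal form therefore has $\mu_k$ zeros on the diagonal, and the other diagonal entries have product $S^{\lambda_k}$. In bases giving this form, use one extra row and one extra column to border each zero into a block $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Put an identity matrix in the remaining $\mu-\mu_k$ rows and columns. With these choices, $P_{\mathbf 1}$ is a unit multiple of $S^\lambda$.

\medskip\noindent
\textit{Step 3: avoiding cancellation.}
For $y\in\{1,\gamma\}^{\Sigma_1}$, multiply row $(\ell,1)$ of the prescribed matrix by $y_\ell$, and column $(\ell,2)$ by $y_\ell^{-1}$, for each $\ell\in\Sigma_1$. The result is still graded and self-adjoint. The sum of its minors is
\[
C(y)\;=\;\sum_iP_i\prod_{i(\ell)=1}y_\ell\prod_{i(\ell)=2}y_\ell^{-1}.
\]
Apply the operation $C\mapsto C|_{y_\ell=\gamma}-\gamma^{-1}C|_{y_\ell=1}$ in each variable. We obtain $(\gamma-\gamma^{-1})^sP_{\mathbf 1}$, which is non-zero in $R$ because $s+\lambda<q$. So some $C(y)$ is non-zero. By Step 1, we may now choose $\Sigma_1$ so that $\sum_iP_i\neq0$.

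\medskip\noindent
\textit{Step 4: the exponents.}
By Proposition \ref{rigid}, choose a rigid set $\Sigma\supset\Sigma_0\cup\Sigma_1$. For indeterminates $x=(x_\ell)_{\ell\in\Sigma}$, put $D(x)=\det(x-B_0)$. Up to a unit of $R$, this is the determinant of the linear forms $x_\ell u_j-r_j$ in any basis of $\HH(\Sigma,R)$.

Use the basis given by $\alpha$, and set $x_\ell=0$ for $\ell\notin\Sigma_1$. The forms become $-\beta_j$ on $\Sigma_0$, $-(x_\ell\beta_j+\alpha_j)$ on $\Sigma_1$, and $-\alpha_j$ elsewhere. Expanding by rows, we find that the coefficient of $\prod_{\ell\in\Sigma_1}x_\ell$ in $D$ is a unit multiple of $\sum_iP_i$.

Let $D_s$ be the homogeneous part of $D$ of degree $s$. Let $\nu:R\to\F_p$ be a linear form which is non-zero on the coefficient just found, and let $\bar D$ be the reduction of $D$ modulo $S$. The top homogeneous part of $\bar D$ is $\prod_{\ell\in\Sigma}x_\ell^2$. Hence
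\[
\prod_{\ell\in\Sigma}x_\ell^2\;\prod_{\ell\in\Sigma_1}x_\ell
\]
is a monomial of maximal total degree in $\nu(D_s)\,\bar D$, with non-zero coefficient. Its exponents are at most $3<p-1$.

By the Combinatorial Nullstellensatz \cite[theorem 1.2]{Alon}, a polynomial with such a monomial does not vanish identically on $(\F_p^\times)^\Sigma$. So there is an $e$ with $D(e)\in R^\times$ and $D_s(e)\neq0$. Since $\det(Z-e^{-1}B_0)=\det(e)^{-1}D(Ze)$, the proposition follows.

\section{Relations in the Iwasawa Module}\label{section6}
Fix $\Sigma$ and $e$ as in Proposition \ref{exponents}. Regard each $e_\ell$ as an integer between $1$ and $p-1$, and put
\[
m_0\;=\;\prod_{\ell\in\Sigma}\ell^{\,e_\ell}.
\]
Let $m=m_0m'$ be as in Theorem \ref{theorem1}. We identify $\Delta\times\Gamma$ with the subgroup of $\Gal(F_m/\Q)$ fixing the real roots of $m$. Put $G=\Gal(F_m/K)=H\rtimes\Gamma$ and $\Lambda=\Z_p[[G]]$. Choose a generator $h$ of $H$ which multiplies $\sqrt[p]{m}$ by $\zeta$, and put $T=h-1$. We have $\gamma h\gamma^{-1}=h^{1+p}$.

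Consider the classes in $H^1(F_m,E[p^\infty])$ which are unramified outside $pm$ and vanish in $H^1(F_{m,w},\tilde E[p^\infty])$ for each $w\mid p$. Let $X$ be the Pontryagin dual of this group. As $G$ is pro-$p$, we have $E(F_m)[p]=0$ and $H^0(F_{m,w},\tilde E[p^\infty])=0$. In particular, for each number field $L\subset F_m$, restriction embeds $\Sel_{p^\infty}(E/L)$ in the dual of $X$.

By (Tam), the inertia invariants of $E[p^\infty]$ are divisible at every place not dividing $pm$. So the dual of $X/pX$ is the subgroup of $H^1(F_m,E[p])$ defined by the analogous local conditions. Inflation-restriction now gives a natural isomorphism
\begin{equation}\label{control}
\Hom_G(X,W)\;\cong\;\HH(\{\ell : \ell\mid m\},W)
\end{equation}
for every finite $\F_p[G]$-module $W$. The local conditions correspond because $F_m/K$ is unramified outside $pm$, and because of the vanishing of $H^0$ above $p$.

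At a place dividing $m'$, all local cohomology of $E[p]\otimes W$ is zero. So for $W=R_j$, the right-hand side of (\ref{control}) is $\HH(\Sigma,R_j)$, and the isomorphism respects the action of $\Delta$.

\begin{prop}\label{relation}
There is a finite column vector $x=(x_j)$ of generators of the $\Lambda$-module $X$, a square matrix $B$ over $\Z_p[[S]]$, a polynomial $Q\in\Z_p[[S]][Z]$, and an element $\theta\in T+T^2\Z_p[T]$, such that:
\begin{enumerate}
\item[(i)] every entry of $\theta x-S^qBx$ lies in $pX+T^pX$;
\item[(ii)] $B^{p-1}\,Q(B^{p-1})\equiv0\bmod p$;
\item[(iii)] $Q(1)$ is a unit, and $Q(0)\notin(p,S^q)$.
\end{enumerate}
\end{prop}
{\it Proof.}
Put $Y=X/(pX+T^pX)$. The group $G/H^p$ is abelian, so $Y$ is a module over the commutative ring $\F_p[[S]][T]/(T^p)$. It suffices to construct the data modulo $(p,T^p)$ and lift them. Let $\theta$ be the component of $T\in\F_p[T]/(T^p)$ in degree one, for the conjugation action of $\Delta$. Then $\theta\equiv T\bmod T^2$.

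Since $G$ is pro-$p$, some $g_0\in G_{F_m}$ acts on $E[p]$ as $-1$. Each class in (\ref{control}) has a unique cocycle which vanishes at $g_0$. Apply (\ref{control}) to the finite quotients of $Y$ and pass to the limit. We obtain a cocycle
\[
\mathbf c:G_K\longrightarrow E[p]\otimes Y
\]
such that the class corresponding to any $\varphi:Y\to W$ is represented by $(1\otimes\varphi)\circ\mathbf c$. For $j=(\ell,i)$ with $\ell\in\Sigma$, let $\mathbf u_j,\mathbf r_j\in Y$ be the $\varepsilon_i$-coordinates of $\mathbf c(\sigma_\ell)$ and $\mathbf c(\tau_\ell)$. As $\Sigma$ is rigid, no non-zero $G$-map $Y\to\F_p$ kills all the $\mathbf u_j$. By Nakayama's lemma they generate $Y$.

The rational number $m/\ell^{e_\ell}$ is a $p$-th power in $\Q_\ell$, since it is a unit and $\ell\not\equiv1\bmod p$. Hence the images of $\tau_\ell$ and $\sigma_\ell$ in $G/H^p$ are $h^{e_\ell}$ and $\gamma^{qb_\ell}$, with $b_\ell\equiv1\bmod p$.

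The cocycle $\mathbf c$ defines a homomorphism from $G_{K_\ell}$ to the pro-$p$ group $(E[p]\otimes Y)\rtimes G/H^p$. The image of $\tau_\ell$ has order dividing $p^2$, and $\ell^{p-1}\equiv1\bmod p^2$. By the relation in the tame Galois group, the images of $\sigma_\ell$ and $\tau_\ell$ commute. This says that
\begin{equation}\label{tame}
(h^{e_\ell}-1)\,\mathbf u_j\;=\;(\gamma^{qb_\ell}-1)\,\mathbf r_j .
\end{equation}
It follows that $\theta Y\subset S^qY$. Thus the $\mathbf u_j$ generate $Y$ over $\F_p[[S]]$, and $\theta^2Y\subset S^{2q}Y$. Using (\ref{tame}) again, we get
\begin{equation}\label{firstorder}
e_\ell\,\theta\,\mathbf u_j\;\equiv\;S^q\,\mathbf r_j\mod S^{2q}Y .
\end{equation}

The quotient $\bar Y=Y/S^qY$ is an $R$-module, and $\Hom_R(\bar Y,R)=\HH(\Sigma,R)$ by (\ref{control}). Since $R$ is self-injective, $\bar Y$ is the $R$-dual of $\HH(\Sigma,R)$. The images of $\mathbf u_j$ and $\mathbf r_j$ are the linear forms $u_j$ and $r_j$. So in $\bar Y$ we have $\mathbf r=B_0\mathbf u$, and $\mathbf u_j$ has degree $-k(j)$.

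Let $x_j$ be the component of $\mathbf u_j\in Y$ in degree $-k(j)$. Then $x_j\equiv\mathbf u_j\bmod S^qY$, so the $x_j$ also generate $Y$ over $\F_p[[S]]$. From (\ref{firstorder}) we obtain a matrix $B$ over $\F_p[[S]]$ with
\begin{equation}\label{exact}
\theta x=S^qBx,\qquad B\equiv e^{-1}B_0\mod S^q .
\end{equation}
After projecting the $j$-th equation to degree $1-k(j)$, we may assume that $B_{jj'}=0$ unless $k(j')=k(j)-1$. This preserves the congruence, because $B_0$ already has this shape.

By Lemma \ref{matrix}, applied to the rigid set $\Sigma$, the matrix $B$ consists of $p-1$ square blocks of the same size, arranged cyclically. So $B^{p-1}$ is block diagonal, and its diagonal blocks are the cyclic products of the blocks of $B$. They have a common characteristic polynomial $P$, and
\[
\det(Z-B)\;=\;P(Z^{p-1}).
\]

Choose $k$ with $\mu_k=\mu$. Applying (\ref{control}) to all the $R_j$, we see that the part of $Y/\theta Y$ in degree $-k$ has rank at least $\mu$ over $\F_p[[S]]$. It is generated by the $x_j$ with $k(j)=k$, and $S^qBx=0$ in $Y/\theta Y$. Hence one block of $B$ has corank at least $\mu$ over $\F_p((S))$. The same is then true of every diagonal block of $B^{p-1}$, and we may write $P(Z)=Z^\mu Q(Z)$.

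Now $Q(1)=\det(1-B)$, while $Q(0)$ is the coefficient of $Z^s$ in $\det(Z-B)$. So (iii) follows from (\ref{exact}) and Proposition \ref{exponents}. In particular $Q(0)\neq0$. On each diagonal block of $B^{p-1}$, the eigenvalue zero therefore has algebraic multiplicity $\mu$ and geometric multiplicity at least $\mu$. It is semisimple, and the Cayley--Hamilton theorem on the complementary subspace gives (ii).

\section{Artin Twists}\label{section7}
Let $n\geq1$, and let $\zeta_n$ be a primitive $p^n$-th root of unity in $\overline\Q_p$. We let $G$ act on $\Q_p(\zeta_n)$, with $h$ acting as multiplication by $\zeta_n$ and $\gamma$ as the automorphism $\zeta_n\mapsto\zeta_n^{1+p}$. For a finite-order character $\psi$ of $\Gamma$, with values generating the field $\Q_p(\psi)$, we put
\[
V_{n,\psi}\;=\;\Q_p(\zeta_n)\otimes_{\Q_p}\Q_p(\psi),
\]
where $G$ acts on the second factor through $\psi$.

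Over $\overline\Q_p$, this is a sum of the representations induced from $H\rtimes\Gamma^{p^{n-1}}$ by the characters $\chi\otimes\psi$, where $\chi$ runs through representatives for the $\Gamma$-orbits of characters of $H$ of order $p^n$. By Clifford theory, every irreducible Artin representation of $G$ which is non-trivial on $H$ occurs in some $V_{n,\psi}$.

\begin{prop}\label{vanishing}
For all $n\geq1$ and all $\psi$, we have $\Hom_\Lambda(X,V_{n,\psi})=0$.
\end{prop}
{\it Proof.}
Put $\pi=\zeta_n-1$ and $z=\psi(\gamma)-1$. Give $V=V_{n,\psi}$ the tensor product of the two $p$-adic absolute values. The powers $\pi^i$ with $0\leq i<p^n-p^{n-1}$ form an orthogonal basis over $\Q_p(\psi)$. The group $G$ acts by isometries, and multiplication by $a\in\Q_p(\zeta_n)$ scales all norms by $|a|$.

We have $\gamma(\pi)-\pi=\zeta_n(\zeta_n^p-1)$, so $|\gamma(\pi)/\pi-1|\leq|\pi|^{p-1}$. Therefore
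\begin{equation}\label{errors}
\|S-z\|\leq|\pi|^{p-1},\qquad\|T^p\|\leq|\pi|^{p-1},\qquad|p|\leq|\pi|^{p-1}.
\end{equation}
The element $\theta$ acts as multiplication by some $\pi'\equiv\pi\bmod\pi^2$.

Suppose that $\varphi:X\to V$ is non-zero. Let $v$ be the column vector $(\varphi(x_j))$, with the maximum norm. Then $v\neq0$, and every element of $\varphi(X)$ has norm at most $\|v\|$. Write $B_z$ and $Q_z$ for the specialisations of $B$ and $Q$ at $S=z$. By Proposition \ref{relation}(i) and (\ref{errors}),
\[
\big\|(\pi'-z^qB_z)\,v\big\|\;\leq\;|\pi|^{p-1}\,\|v\| .
\]
If $|z|^q<|\pi|$, the left-hand side equals $|\pi|\,\|v\|$, which is impossible. So we may assume that $|z|^q\geq|\pi|$.

The operator $c=\pi'z^{-q}$ now has norm at most one, and commutes with $B_z$. For $\Phi(Z)=Z^{p-1}Q_z(Z^{p-1})$, the difference $\Phi(c)-\Phi(B_z)$ is the product of $c-B_z$ with an operator of norm at most one. Also $\Phi(B_z)$ is divisible by $p$, by Proposition \ref{relation}(ii). It follows that
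\[
\|\Phi(c)\,v\|\;\leq\;|\pi|^{p-1}\,|z|^{-q}\,\|v\| .
\]
Dividing by the factor $c^{p-1}$, we obtain
\begin{equation}\label{final}
\big\|Q_z(c^{p-1})\,v\big\|\;\leq\;|z|^{(p-2)q}\,\|v\|\;\leq\;|z|^q\,\|v\| .
\end{equation}
If $\psi$ has order $p^a$, then $|\pi|=|z|^{p^{a-n}}$. There are two cases.

\medskip\noindent
\textit{Case 1: $p^{a-n}>q$.} Here $p^{a-n}\geq pq$, so $\|c\|\leq|z|^q$. Since $Q(0)\notin(p,S^q)$ and $|p|\leq|z|^q$, we have $|Q_z(0)|>|z|^q$. The left-hand side of (\ref{final}) is therefore $|Q_z(0)|\,\|v\|$, a contradiction.

\medskip\noindent
\textit{Case 2: $p^{a-n}=q$.} The Eisenstein equations for $\pi$ and $z$ show that
\[
(\pi')^{p^n-p^{n-1}}/p\qquad\text{and}\qquad z^{p^a-p^{a-1}}/p
\]
are both congruent to $-1$ modulo the maximal ideal. So $U=c^{p-1}$ satisfies $\|U^{p^{n-1}}-1\|<1$, and $U-1$ is topologically nilpotent. As $Q_z(1)$ is a unit, $Q_z(U)$ is invertible in the ring of operators of norm at most one. It is therefore an isometry, which again contradicts (\ref{final}). This proves the proposition.

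\medskip
We can now prove the main results. Let $L/\Q$ be a finite Galois extension with $K\subset L\subset F_m$. The Pontryagin dual of $\Sel_{p^\infty}(E/L)$ is a quotient of $X$. Let $\mathcal X_L$ be its tensor product with $\Q_p$. By Proposition \ref{vanishing}, $H$ acts trivially on $\mathcal X_L$.

For a subfield $L'\subset L$, the corank of $\Sel_{p^\infty}(E/L')$ is the dimension of the invariants of $\Gal(F_m/L')$ in $\mathcal X_L$. These are also the invariants of $\Gal(F_m/L')\,H$, whose fixed field is $L'\cap\Q(\mu_{p^\infty})$. This proves Theorem \ref{theorem1}.

Next we consider torsion. We have seen that $E(F_m)[p]=0$. The torsion points of order prime to $p$ generate a Galois subextension of $F_m/\Q$ which is unramified at $p$. An inertia group at $p$ surjects onto $\Delta\times\Gamma$, and the commutators of a lift of $\delta$ with $H$ generate $H$. So the normal closure of this inertia group is all of $\Gal(F_m/\Q)$, and
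\[
E(F_m)_{\mathrm{tors}}\;=\;E(\Q)_{\mathrm{tors}}.
\]

Let $P\in E(L)$, with $L$ as above. Since $H$ acts trivially on $\mathcal X_L$, it acts trivially on $E(L)\otimes\Q$. The map $\eta\mapsto\eta P-P$ is thus a continuous homomorphism from the pro-$p$ group $H$ to $E(\Q)_{\mathrm{tors}}$, which has order prime to $p$. It must be zero, so $P\in E(\Q(\mu_{p^\infty}))$. Together with the theorem of Kato and Rohrlich, and the equality $\Q(\sqrt[p^n]{m})\cap\Q(\mu_{p^\infty})=\Q$, this proves Theorem \ref{theorem2}.

\medskip\noindent
{\bf Remark:}
As an example, take the rank two curve $E:y^2+y=x^3+x^2-2x$, of conductor and discriminant $389$, and $p=5$. It has nine points over $\F_5$, so $a_5(E)=-3$. It is semistable and has no rational $5$-isogeny, so its mod $5$ representation is surjective \cite{Serre72}. Finally, $-389\equiv1\bmod5$. Our hypotheses are satisfied, so for infinitely many $m$ the group $E(\Q(\mu_{5^\infty},m^{1/5^\infty}))$ is finitely generated, and $E(\Q(\sqrt[5^n]{m}))\cong\Z^2$ for every $n$.

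\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon, \textit{Combinatorial Nullstellensatz}, Combin. Probab. Comput. 8 (1999).

\bibitem{CFKS} J.~Coates, T.~Fukaya, K.~Kato and R.~Sujatha, \textit{Root numbers, Selmer groups, and non-commutative Iwasawa theory}, J. Algebraic Geom. 19 (2010).

\bibitem{DDT} H.~Darmon, F.~Diamond and R.~Taylor, \textit{Fermat's Last Theorem}, in Current Developments in Mathematics 1995, International Press.

\bibitem{DT} H.~Darmon and Y.~Tian, \textit{Heegner points over towers of Kummer extensions}, Canad. J. Math. 62 (2010).

\bibitem{DDcomp} T.~Dokchitser and V.~Dokchitser, \textit{Computations in non-commutative Iwasawa theory}, with an appendix by J.~Coates and R.~Sujatha, Proc. London Math. Soc. 94 (2007).

\bibitem{DDparity} T.~Dokchitser and V.~Dokchitser, \textit{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. 172 (2010).

\bibitem{Vlad} V.~Dokchitser, \textit{Root numbers of non-abelian twists of elliptic curves}, Proc. London Math. Soc. 91 (2005).

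\bibitem{GZ} H.~Geng and S.~Zhai, \textit{On Greenberg's conjecture for elliptic curves}, arXiv:2612.29268.

\bibitem{HV} Y.~Hachimori and O.~Venjakob, \textit{Completely faithful Selmer groups over Kummer extensions}, Doc. Math., Extra Volume Kato (2003).

\bibitem{Kato} K.~Kato, \textit{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \textit{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. 178 (2013).

\bibitem{KN} D.~Kriz and A.~C.~Nordentoft, \textit{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

\bibitem{Mazur} B.~Mazur, \textit{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972).

\bibitem{MRkoly} B.~Mazur and K.~Rubin, \textit{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).

\bibitem{MRorg} B.~Mazur and K.~Rubin, \textit{Organizing the arithmetic of elliptic curves}, Adv. Math. 198 (2005).

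\bibitem{MRstab} B.~Mazur and K.~Rubin, \textit{Diophantine stability}, with an appendix by M.~Larsen, Amer. J. Math. 140 (2018).

\bibitem{Rohrlich} D.~Rohrlich, \textit{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem{Serre72} J.-P.~Serre, \textit{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

\bibitem{Serre81} J.-P.~Serre, \textit{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).

\bibitem{Xu} R.~Xu, \textit{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.

\end{thebibliography}
\end{document}
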